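\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}

\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GM}{\mathrm{GLOBAL}}
\newcommand{\SDP}{\mathrm{SDP}}
\newcommand{\ROUND}{\mathrm{ROUND}}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\allowdisplaybreaks

\title{\bf Computing $1.5144$-approximate pure Nash equilibria\\ in cut games via Gaussian threshold rounding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Exact pure Nash equilibria of cut games are PLS-hard to find. The best approximation factor known to be achievable in polynomial time is $2.7371$, by a randomized algorithm of Caragiannis and Jiang from STOC 2023. We lower the factor to $1.5144$ with a deterministic algorithm. Like theirs, it combines moves of single players with simultaneous moves that are found by semidefinite programming. The improvement comes from a tighter relaxation and a different rounding: we project the vectors on a Gaussian direction, square the positive parts, and choose a level set. The effect of this rounding on an edge has a closed form, so the analysis needs no computer verification. We also prove that computing a $(1+n^{-c})$-approximate equilibrium of an $n$-player cut game is PLS-hard for every constant $c>0$.
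\end{abstract}

\section{Introduction}
In a cut game, the players are the nodes of an edge-weighted graph. Every player chooses one of two sides and is paid the weight of her edges to the other side. When a player switches sides, her utility and the weight of the cut change by the same amount. The pure Nash equilibria are therefore the locally maximum cuts. They always exist, but finding one is PLS-complete~\cite{SY91}.

This motivates the search for $\rho$-approximate equilibria, in which nobody can multiply her utility by more than $\rho$ by switching. The requirement applies to every player, however light her edges are, so a cut of nearly maximum weight need not meet it. The difficult instances are those whose weights range over many orders of magnitude. There, a move by a light player may set off moves by heavier and heavier players, each of which unsettles the lighter ones again.

Bhalgat, Chakraborty, and Khanna~\cite{BCK10} showed how to compute $(3+\varepsilon)$-approximate equilibria in polynomial time. Caragiannis and Jiang~\cite{CJ23} replaced $3$ by $\frac{1+2\sqrt{13}}{3}\approx 2.7371$, which is, to our knowledge, the best bound so far. They asked how close to $1$ the factor can be brought, and whether any inapproximability can be proved.

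\paragraph{Our results and techniques.}
We give a deterministic algorithm that computes a $(\rho+\varepsilon)$-approximate equilibrium in time polynomial in the input size and $1/\varepsilon$, where
\[
\rho=1+\frac{4}{\pi+2}\cdot\arctan\frac{4}{\pi+2}=1.51436\ldots
\]
For small $\varepsilon$, every player thus collects more than $39.7\%$ of the weight of her edges. The corresponding figures are $26.7\%$ in~\cite{CJ23} and $50\%$ in an exact equilibrium. The algorithm also handles party affiliation games. On the negative side, we show that $\rho$ cannot be replaced by $1$ in this result unless all problems in PLS can be solved in polynomial time.

We keep the outline of~\cite{CJ23}. The players are grouped into blocks by their total incident weight, and the blocks are processed from heavy to light. A block is first prepared by \emph{global moves}, in which many players switch together, and is then finalized by \emph{local moves} of single players. Our preparation ensures that no set of its players can increase the cut by much more than a fraction $\delta=\frac{\rho-1}{\rho+1}$ of its volume, that is, of the sum of its weighted degrees. Each local move gains slightly more than a fraction $\delta$ of the mover's weighted degree. The local moves must then have small total volume, and they hardly disturb the blocks that are already final.

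The main task is the preparation. We must either certify that no set gains much more than a fraction $\delta$ of its volume, or find a set with noticeably positive gain. In~\cite{CJ23}, the analogous task is solved by rotating the unit vectors of a semidefinite program and cutting them with a random hyperplane. We relax the $0/1$ indicator of the set to vectors $v_j$ of length at most $1$, and impose the triangle inequalities that involve the origin. We then draw a Gaussian vector $g$, give player $j$ the score $\max\{g\cdot v_j,0\}^2$, and consider the level sets of the scores. Separating the endpoints of an edge is a profit if the edge is currently uncut and a loss otherwise. So we need both a lower and an upper bound on the expected difference of two scores. We compute this expectation exactly and derive the two bounds by elementary calculus.

\paragraph{Related work.}
The class PLS is due to Johnson, Papadimitriou, and Yannakakis~\cite{JPY88}. The scheme of blocks and phases was introduced for congestion games by Caragiannis, Fanelli, Gravin, and Skopalik~\cite{CFGS11}, and was carried over to constraint satisfaction games in~\cite{CFG17}. The idea of adding global moves found by semidefinite programming belongs to Caragiannis and Jiang~\cite{CJ23}, whose paper is the closest to ours. We borrow this architecture but do not rely on any of their lemmas. Our stability condition has the form of the conclusion of Ekeland's variational principle~\cite{E74}. A similar comparison between the gain of a set and its size is used by Balliu et al.~\cite{B25} in distributed algorithms for locally optimal cuts.

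Semidefinite rounding for cut problems goes back to Goemans and Williamson~\cite{GW95}, and triangle inequalities with a reference vector appear in the work of Feige and Goemans~\cite{FG95}. Sweeping over the level sets of squared coordinates is the classical step in the proof of Cheeger's inequality~\cite{A86}. Gaussian projections followed by such sweeps have been used for expansion problems~\cite{LRV13,RST10}. Our contribution to this technique is a two-sided estimate with explicit constants, which makes it applicable to an objective with coefficients of both signs. We remove the randomness by discretization and conditional expectations, in the spirit of~\cite{EIO02,MR99}.

Our hardness proof also uses some known devices: the consistency graph of~\cite{FGLSS96}, and gates with geometrically decreasing weights as in~\cite{SY91}. Like the inapproximability proof of Skopalik and V\"ocking~\cite{SV08} for congestion games, it devotes a separate weight scale to each bit of a solution.

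\paragraph{Roadmap.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} describes the algorithm and ends with our main result, Theorem~\ref{thm:main}. Global moves are analyzed in Section~\ref{sec:global}, and the theorem is proved in Section~\ref{sec:proof}. The two inequalities behind the rounding are established in Section~\ref{sec:rounding}. Section~\ref{sec:open} states the hardness result and some open questions. The appendix contains all remaining proofs.

\section{Preliminaries}\label{sec:prelim}
A \emph{cut game} is given by a graph on a set $\N$ of $n\geq2$ players, with edge set $E$ and non-negative rational weights $w_{jk}$. A \emph{state} $S$ places every player on one of two sides, and an edge is \emph{cut} if its endpoints are on different sides. The \emph{utility} $u_j(S)$ is the weight of the cut edges at $j$, and the \emph{potential} $\Phi(S)$ is the weight of all cut edges. We write $U_j$ for the weight of all edges at $j$, and $\vol(R)=\sum_{j\in R}U_j$ for the \emph{volume} of $R\subseteq\N$. Players with $U_j=0$ can be placed arbitrarily, so the algorithm assumes that there are none.

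Let $S\oplus R$ be the state obtained from $S$ when all players of $R$ switch sides, and let
\[
\gain_S(R)=\Phi(S\oplus R)-\Phi(S).
\]
We omit the braces around singletons. Player $j$ has a \emph{$p$-move} if $u_j(S\oplus j)>p\cdot u_j(S)$. A state in which nobody has a $p$-move is a \emph{$p$-approximate (pure Nash) equilibrium}. Given $S$, we set $\sigma_{jk}=-1$ if the edge $(j,k)$ is cut and $\sigma_{jk}=1$ otherwise. Two simple claims, proved in the appendix, contain all that we need to know about the game.

\begin{claim}\label{claim:move}
For $p\geq1$, player $j$ has no $p$-move at $S$ if and only if $\gain_S(j)\leq\frac{p-1}{p+1}\cdot U_j$.
\end{claim}

\begin{claim}\label{claim:gain}
For every state $S$ and every $R\subseteq\N$,
\[
\gain_S(R)=\sum_{(j,k)\in E}\sigma_{jk}w_{jk}\,|\mathbf 1_R(j)-\mathbf 1_R(k)|\leq\vol(R).
\]
Moreover, $|\gain_{S\oplus R}(j)-\gain_S(j)|\leq2\vol(R)$ for every $j\notin R$.
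\end{claim}

Throughout the paper we use the constants
\[
\kappa=\frac4{\pi+2}\approx0.7780,\qquad \rho=1+\kappa\arctan\kappa\approx1.5144,\qquad \delta=\frac{\rho-1}{\rho+1}\approx0.2046.
\]
For $\eta>0$ and $L\subseteq\N$, we call a state $S$ \emph{$\eta$-stable for $L$} if
\[
\gain_S(R)\leq\delta\cdot\vol(R)+\eta\qquad\text{for every }R\subseteq L.
\]
Finally, $x_+^2$ stands for $(\max\{x,0\})^2$, and $\|\cdot\|$ is the Euclidean norm.

\section{The algorithm}\label{sec:alg}
Algorithm~\ref{alg:main} receives a cut game and a rational $\varepsilon\in(0,1/4]$. It sets $\gamma=\varepsilon/12$ and $\Delta=\lceil4n/\gamma^2\rceil$, and picks a rational $\tau\in[\delta+\gamma,\delta+2\gamma]$ with $O(\log(1/\varepsilon))$ bits. For $i\geq1$, let
\[
W_i=\Delta^{1-i}\max_{j\in\N}U_j,\qquad L_i=\{j\in\N:U_j\leq W_i\},\qquad B_i=L_i\setminus L_{i+1}.
\]
The sets $B_i$ are the \emph{blocks}. Let $m$ be the index of the last non-empty block, and put $B_0=\emptyset$. In phase $i$, the players of $B_i$ make local moves and the lighter players, those of $L_{i+1}$, make global moves. The players of $B_i$ never move after this phase.

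\begin{algorithm}[ht]
\caption{Computing an approximate equilibrium}\label{alg:main}
\begin{algorithmic}[1]
\STATE $S\leftarrow$ any state
\FOR{phase $i\leftarrow0$ to $m$ with $B_i\cup B_{i+1}\neq\emptyset$}
\REPEAT
\WHILE{some $j\in B_i$ has $\gain_S(j)>\tau\cdot U_j$}
\STATE $S\leftarrow S\oplus j$ \hfill (local move)
\ENDWHILE
\STATE $R\leftarrow\GM(S,L_{i+1},W_{i+2})$
\STATE $S\leftarrow S\oplus R$ \hfill (global move, if $R\neq\emptyset$)
\UNTIL{$R=\emptyset$}
\ENDFOR
\RETURN $S$
\end{algorithmic}
\end{algorithm}

The routine $\GM(S,L,\eta)$, given as Algorithm~\ref{alg:global}, looks for a subset of $L$ with gain above $\eta/(2n)$. It first calls the routine $\SDP$, which deals with the following semidefinite program in vectors $v_j\in\R^n$:
\begin{align*}
\text{maximize}\quad&Z=\sum_{(j,k)\in E}w_{jk}\Big(\sigma_{jk}\|v_j-v_k\|^2-\delta\big(\|v_j\|^2+\|v_k\|^2\big)\Big)\\
\text{subject to}\quad&0\leq v_j\cdot v_k\leq\|v_j\|^2\leq1\quad\text{for all }j,k\in\N,\\
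&v_j=0\quad\text{for all }j\notin L.
\end{align*}
In an intended solution, the players who switch share one unit vector and all others have the zero vector. The routine returns the rational Gram matrix $X$ of a feasible solution whose value is within $\eta/4$ of the optimum.

The rounding is based on a random experiment. Draw a standard Gaussian vector $g\in\R^n$ and give player $j$ the \emph{score} $z_j(g)=(g\cdot v_j)_+^2$. We measure the quality of a vector $z$ of scores by
\[
F(z)=\sum_{(j,k)\in E}\sigma_{jk}w_{jk}\,|z_j-z_k|-\frac{\eta}{2n}\sum_{j\in\N}z_j.
\]
The routine $\ROUND$ is the deterministic version of this experiment. It discretizes $g$ and the vectors, and fixes the coordinates of $g$ one by one so that the conditional expectation of $F$ never decreases. Its details are in the proof of Claim~\ref{claim:implementation}.

\begin{algorithm}[ht]
\caption{The routine $\GM(S,L,\eta)$}\label{alg:global}
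\begin{algorithmic}[1]
\STATE \textbf{if} $L=\emptyset$ \textbf{then return} $\emptyset$
\STATE $X\leftarrow\SDP(S,L,\eta)$
\STATE $z\leftarrow\ROUND(S,L,\eta,X)$
\STATE $R\leftarrow$ a set of largest gain among the level sets $R_t=\{j\in L:z_j>t\}$, $t\geq0$
\STATE \textbf{if} $\gain_S(R)>\eta/(2n)$ \textbf{then return} $R$ \textbf{else return} $\emptyset$
\end{algorithmic}
\end{algorithm}

We can now state our main result.

\begin{theorem}\label{thm:main}
Let $\rho=1+\frac4{\pi+2}\arctan\frac4{\pi+2}<1.5144$. For every cut game and every rational $\varepsilon\in(0,1/4]$, Algorithm~\ref{alg:main} returns a $(\rho+\varepsilon)$-approximate pure Nash equilibrium. It is deterministic and runs in time polynomial in the input size and $1/\varepsilon$.
\end{theorem}

\section{Properties of global moves}\label{sec:global}
Fix a call $\GM(S,L,\eta)$. The goal of this section is to show that the call can return $\emptyset$ only if $S$ is $\eta$-stable for $L$. We first check that the semidefinite program detects instability.

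\begin{lemma}\label{lem:relax}
If $S$ is not $\eta$-stable for $L$, the optimum of the semidefinite program exceeds $\eta$.
\end{lemma}
\begin{proof}
Let $R\subseteq L$ violate stability. Assign a common unit vector to the players of $R$ and the zero vector to the rest. This solution is feasible, and by Claim~\ref{claim:gain} its value is $\gain_S(R)-\delta\vol(R)>\eta$.
\end{proof}

The next lemma describes the effect of the rounding on one edge and determines the value of $\rho$. We prove it in Section~\ref{sec:rounding}. For $a,b\in\R^n$ and a standard Gaussian vector $g$, define
\[
D(a,b)=\E\left|(g\cdot a)_+^2-(g\cdot b)_+^2\right|.
\]

\begin{lemma}\label{lem:edge}
If $0\leq a\cdot b\leq\min\{\|a\|^2,\|b\|^2\}$, then
\begin{equation}\label{eq:lower}
\pi\kappa\cdot D(a,b)\geq\|a-b\|^2
\end{equation}
and
\begin{equation}\label{eq:upper}
\pi\kappa\cdot D(a,b)\leq\rho\,\|a-b\|^2+(\rho-1)\,a\cdot b.
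\end{equation}
\end{lemma}

\begin{lemma}\label{lem:expectation}
Every feasible solution of value $Z\geq0$ satisfies $\E[F(z(g))]\geq Z/2-\eta/4$.
\end{lemma}
\begin{proof}
Note that $1-\delta=\frac2{\rho+1}$ and $1+\delta=\frac{2\rho}{\rho+1}$. Put $\mu=(1-\delta)\pi\kappa$. Since $\pi\kappa<2.45<\rho+1$, we have $0<\mu<2$.

Consider an edge $(j,k)$ and let $a=v_j$ and $b=v_k$. The constraints of the program make Lemma~\ref{lem:edge} applicable. They also give $\|a-b\|^2\leq\|a\|^2+\|b\|^2$, so \eqref{eq:lower} implies
\[
\mu D(a,b)\geq(1-\delta)\|a-b\|^2\geq\|a-b\|^2-\delta\big(\|a\|^2+\|b\|^2\big).
\]
The right-hand side of \eqref{eq:upper} equals $\rho(\|a\|^2+\|b\|^2)-(\rho+1)\,a\cdot b$. Therefore
\[
\mu D(a,b)\leq(1+\delta)\big(\|a\|^2+\|b\|^2\big)-2\,a\cdot b=\|a-b\|^2+\delta\big(\|a\|^2+\|b\|^2\big).
\]
Using the first bound when $\sigma_{jk}=1$ and the second when $\sigma_{jk}=-1$, we obtain
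\[
\sum_{(j,k)\in E}\sigma_{jk}w_{jk}D(v_j,v_k)\geq Z/\mu\geq Z/2.
\]
The left-hand side is the expectation of the first sum in $F$. As $\E[z_j(g)]=\|v_j\|^2/2\leq1/2$, the subtracted term has expectation at most $\eta/4$.
\end{proof}

Numerical precision and derandomization are handled by the following claim, whose proof is in the appendix.

\begin{claim}\label{claim:implementation}
The routines $\SDP$ and $\ROUND$ can be implemented deterministically in time polynomial in their input size and $\vol(L)/\eta$. The output $z$ of $\ROUND$ is rational, non-negative, zero outside $L$, and satisfies $F(z)\geq\E[F(z(g))]-\eta/10$.
\end{claim}

\begin{lemma}\label{lem:global}
If $\GM(S,L,\eta)$ returns $\emptyset$, then $S$ is $\eta$-stable for $L$.
\end{lemma}
\begin{proof}
Suppose that $S$ is not $\eta$-stable for $L$. Then $L\neq\emptyset$, and by Lemma~\ref{lem:relax} the computed solution has value $Z>3\eta/4$. Lemma~\ref{lem:expectation} and Claim~\ref{claim:implementation} give $F(z)\geq(\frac38-\frac14-\frac1{10})\eta>0$. Now $z_j=\int_0^\infty\mathbf 1_{R_t}(j)\,dt$ and $|z_j-z_k|=\int_0^\infty|\mathbf 1_{R_t}(j)-\mathbf 1_{R_t}(k)|\,dt$. Hence, by Claim~\ref{claim:gain},
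\[
0<F(z)=\int_0^\infty\Big(\gain_S(R_t)-\frac\eta{2n}|R_t|\Big)\,dt.
\]
The integrand is positive for some $t$. The corresponding set $R_t$ is non-empty, so its gain exceeds $\eta/(2n)$, and the routine returns a non-empty set.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Both the approximation guarantee and the running time follow from one bound on the activity within a phase.

\begin{lemma}\label{lem:phase}
Consider any moment of phase $i$. Let $V$ be the sum of the values $U_j$ of the movers over all local moves made so far in this phase, counted with repetitions. Let $\Gamma$ be the total gain of the global moves made so far in this phase. Then $\gamma V+\Gamma\leq nW_{i+1}$.
\end{lemma}
\begin{proof}
Let $S$ be the state at the start of the phase and $S\oplus R$ the current state. If $B_i=\emptyset$, then $V=0$ and $R\subseteq L_{i+1}$, so $\Gamma=\gain_S(R)\leq\vol(R)\leq nW_{i+1}$.

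Otherwise $i\geq1$ and phase $i-1$ was executed. It ended with the call $\GM(S,L_i,W_{i+1})$ returning $\emptyset$, so $S$ is $W_{i+1}$-stable for $L_i$ by Lemma~\ref{lem:global}. We have $R\subseteq L_i$, and every player of $R$ either has made a local move or belongs to $L_{i+1}$. Thus $\vol(R)\leq V+nW_{i+1}$. The gains of all moves so far add up to $\gain_S(R)$, and so
\[
(\delta+\gamma)V+\Gamma\leq\tau V+\Gamma\leq\gain_S(R)\leq\delta\,(V+nW_{i+1})+W_{i+1}.
\]
It remains to cancel $\delta V$ and to note that $\delta n+1\leq n$.
\end{proof}

\begin{lemma}\label{lem:equilibrium}
The state returned by Algorithm~\ref{alg:main} is a $(\rho+\varepsilon)$-approximate equilibrium.
\end{lemma}
\begin{proof}
Let $j\in B_i$. Let $S$ be the state at the end of phase $i$ and $S\oplus R$ the final state. Then $\gain_S(j)\leq\tau U_j$ and $R\subseteq L_{i+1}$. A player of $R\cap B_{i+1}$ must have made a local move in phase $i+1$, so Lemma~\ref{lem:phase} gives $\vol(R\cap B_{i+1})\leq nW_{i+2}/\gamma$. The other players of $R$ lie in $L_{i+2}$ and have volume at most $nW_{i+2}$. By the choice of $\Delta$,
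\[
2\vol(R)\leq4nW_{i+2}/\gamma\leq\gamma W_{i+1}<\gamma U_j.
\]
Claim~\ref{claim:gain} now yields $\gain_{S\oplus R}(j)\leq(\tau+\gamma)U_j\leq(\delta+3\gamma)U_j$. By Claim~\ref{claim:move}, player $j$ has no $p$-move in the final state for $p=\frac{1+\delta+3\gamma}{1-\delta-3\gamma}$. The function $\frac{1+x}{1-x}$ equals $\rho$ at $x=\delta$ and has derivative below $4$ on $[0,0.27]$. Since $\delta+3\gamma<0.27$, we conclude that $p\leq\rho+12\gamma=\rho+\varepsilon$.
\end{proof}

\begin{lemma}\label{lem:time}
Algorithm~\ref{alg:main} stops after $O(n^2/\varepsilon)$ local moves and $O(n^4/\varepsilon^2)$ calls to $\GM$.
\end{lemma}
\begin{proof}
At most $n$ blocks are non-empty, so at most $2n$ phases are executed. In phase $i$, a local move adds more than $W_{i+1}$ to $V$, and a global move adds more than $W_{i+2}/(2n)$ to $\Gamma$. By Lemma~\ref{lem:phase}, the phase has at most $n/\gamma$ local moves and at most $2n^2\Delta$ global moves. Every call to $\GM$ except the last one of the phase produces a global move.
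\end{proof}

In every call to $\GM$ we have $\vol(L)/\eta\leq nW_{i+1}/W_{i+2}=n\Delta$, and there are at most $n+1$ distinct level sets. The number $m$ and the encoding lengths of the $W_i$ are polynomial in the input size. By Claim~\ref{claim:implementation}, each call therefore takes time polynomial in the input size and $1/\varepsilon$. Together with Lemmas~\ref{lem:equilibrium} and~\ref{lem:time}, this proves Theorem~\ref{thm:main}.

\section{Properties of Gaussian threshold rounding}\label{sec:rounding}
We turn to the proof of Lemma~\ref{lem:edge}. If $a$ and $b$ are linearly dependent, the hypothesis forces them to be equal or one of them to be zero. For $a=b$, both inequalities are trivial. For $b=0$ we have $D(a,b)=\|a\|^2/2$, and they hold because $\pi\kappa/2\approx1.222$ lies in $[1,\rho]$. The case $a=0$ is symmetric.

Now let $a$ and $b$ be linearly independent. Both inequalities are homogeneous of degree two, so we may assume that the line through the points $a$ and $b$ is at distance $1$ from the origin. In suitable orthonormal coordinates of the plane they span, $a=(1,s)$ and $b=(1,-t)$ with $s+t>0$. Then
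\[
\|a-b\|^2=(s+t)^2,\quad a\cdot b=1-st,\quad\|a\|^2-a\cdot b=s(s+t),\quad\|b\|^2-a\cdot b=t(s+t).
\]
The hypothesis of the lemma thus says that $s,t\geq0$ and $st\leq1$.

We may take $g=(g_1,g_2)$ to be a standard Gaussian vector of this plane. The difference $g\cdot a-g\cdot b=(s+t)g_2$ has the sign of $g_2$, and $x_+^2$ is non-decreasing in $x$. Hence
\[
D(a,b)=q(s)-q(-t),\qquad\text{where }q(u)=\E\big[\sgn(g_2)\,(g_1+ug_2)_+^2\big].
\]
Replacing $g_2$ by $-g_2$ shows that $q$ is odd. To evaluate it at $u=\tan\beta$ with $\beta\in[0,\pi/2)$, write $g=\|g\|(\cos(\alpha+\beta),\sin(\alpha+\beta))$. Here $\alpha$ is uniform in $(-\pi,\pi]$ and independent of $\|g\|$, and $\E\|g\|^2=2$. The quantity $g_1+ug_2=\|g\|\cos\alpha/\cos\beta$ is positive for $|\alpha|<\pi/2$, and in this range $g_2$ has the sign of $\alpha+\beta$. Consequently,
\[
q(u)=\frac{1+u^2}\pi\int_{-\pi/2}^{\pi/2}\sgn(\alpha+\beta)\cos^2\alpha\,d\alpha=\frac{1+u^2}\pi\int_{-\beta}^{\beta}\cos^2\alpha\,d\alpha=\frac{(1+u^2)\beta+u}{\pi}.
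\]
We have shown that
\begin{equation}\label{eq:closed}
\pi D(a,b)=\psi(s)+\psi(t),\qquad\text{where }\psi(u)=u+(1+u^2)\arctan u.
\end{equation}
The derivatives of $\psi$ are
\[
\psi'(u)=2+2u\arctan u,\qquad\psi''(u)=2\arctan u+\frac{2u}{1+u^2},\qquad\psi'''(u)=\frac4{(1+u^2)^2}.
\]

\subsection{Proof of inequality~(\ref{eq:lower}) in Lemma~\ref{lem:edge}}
Let $\lambda(u)=\kappa\psi(u)-u^2$. By \eqref{eq:closed}, we have to prove that
\begin{equation}\label{eq:lambda}
\lambda(s)+\lambda(t)-2st\geq0.
\end{equation}
From $\kappa(1+\pi/2)=2$ we get
\[
\lambda(0)=0,\qquad\lambda(1)=1,\qquad\lambda'(0)=2\kappa,\qquad\lambda'(1)=\kappa,\qquad\lambda''(1)=0.
\]
Since $\lambda'''>0$, the function $\lambda'$ is convex and attains its minimum $\kappa$ at $1$. In particular, $\lambda$ is non-negative on $[0,\infty)$ and concave on $[0,1]$. For $0<u\leq1$, the convexity of $\lambda'$ gives $\lambda'(u)\leq\kappa(2-u)\leq\kappa/u$. For $u\geq1$, we have $\lambda'(u)\geq\kappa\geq\kappa/u$. Integrating from $1$ in either direction yields
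\begin{equation}\label{eq:log}
\lambda(u)\geq1+\kappa\ln u\qquad\text{for all }u>0.
\end{equation}

Assume by symmetry that $t\leq s$. If $s\leq1$, concavity gives $\lambda(s)+\lambda(t)\geq s+t\geq2st$. If $s>1$, then $t$ lies in $[0,1/s]\subseteq[0,1]$. On this interval the left-hand side of \eqref{eq:lambda} is concave in $t$, so it is enough to check the endpoints. At $t=0$ it equals $\lambda(s)\geq0$. At $t=1/s$ it equals $\lambda(s)+\lambda(1/s)-2$, which is non-negative by \eqref{eq:log}.\qed

\subsection{Proof of inequality~(\ref{eq:upper}) in Lemma~\ref{lem:edge}}
By \eqref{eq:closed}, it suffices to prove that, for all $s,t\geq0$,
\[
P(s,t):=\kappa\big(\psi(s)+\psi(t)\big)-\rho\,(s+t)^2-(\rho-1)(1-st)\leq0.
\]
Write $r=s+t$.

\paragraph{The case $t=0$.}
The inequality $P(r,0)\leq0$ is equivalent to
\[
\kappa\arctan r+\frac{1+\kappa r}{1+r^2}\leq\rho.
\]
The left-hand side has derivative $2(\kappa-r)/(1+r^2)^2$. Its maximum is therefore attained at $r=\kappa$, where it equals $\kappa\arctan\kappa+1=\rho$.

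\paragraph{The case $r\geq2/5$.}
On $[0,\infty)$, the function $\psi''$ is increasing and concave with $\psi''(0)=0$, and hence subadditive. Using $\arctan u\geq u/(1+u^2)$ and $\arctan\kappa<0.67$, we get
\[
\psi''(s)+\psi''(t)\geq\psi''(r)\geq\psi''(2/5)\geq\frac{40}{29}>2\arctan\kappa.
\]
So, for fixed $r$ and $s\in[0,r]$,
\[
\frac{d^2}{ds^2}P(s,r-s)=\kappa\big(\psi''(s)+\psi''(r-s)\big)-2\kappa\arctan\kappa>0.
\]
By convexity and symmetry, $P(s,t)\leq P(r,0)$, which is non-positive by the first case.

\paragraph{The case $r\leq2/5$.}
From $\arctan u\leq u$ we get $\psi(s)+\psi(t)\leq2r+r^3\leq2r+0.4r^2$. We also have $st\leq r^2/4$, $\kappa<0.78$, and $1.51<\rho<1.52$. Hence
\[
P(s,t)\leq1.56r+0.312r^2-1.51r^2-0.51+0.13r^2\leq1.56r-r^2-0.51.
\]
The last expression is increasing on $[0,2/5]$ and equals $-0.046$ at $r=2/5$.\qed

\section{Extensions and open problems}\label{sec:open}
Theorem~\ref{thm:main} extends to party affiliation games, where some edges pay their endpoints for being on the same side. Call an edge satisfied if it pays, and read ``satisfied'' for ``cut'' in the definitions of $u_j$, $\Phi$, and $\sigma_{jk}$. An edge still changes status precisely when exactly one of its endpoints switches. Claims~\ref{claim:move} and~\ref{claim:gain} use nothing else, so the whole proof applies.

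The constant $\rho$ in Theorem~\ref{thm:main} cannot be lowered all the way to $1$, unless every problem in PLS has a polynomial-time algorithm. This is a consequence of the next result, which we prove in the appendix.

\begin{theorem}\label{thm:hard}
For every constant $c>0$, it is PLS-hard to compute a $(1+n^{-c})$-approximate pure Nash equilibrium of a cut game with $n$ players.
\end{theorem}

We do not know whether the problem is hard for some constant factor above $1$. If it is not, an algorithm will have to avoid our notion of stability. Indeed, a set or its complement has volume at most the total edge weight, which is at most twice the weight $\Phi^*$ of a maximum cut. A state that is $\eta$-stable for $\N$ thus has potential at least $(1-2\delta)\Phi^*-\eta$. Approximating $\Phi^*$ within any constant above $16/17$ is NP-hard~\cite{H01}, so such states cannot be found efficiently with an arbitrarily small constant in place of $\delta$, unless $\mathrm P=\mathrm{NP}$. Determining the smallest constant for which they can be found is a second open problem.

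\begin{thebibliography}{99}\small
\bibitem{A86} N. Alon. Eigenvalues and expanders. \emph{Combinatorica}, 6(2), 1986.
\bibitem{B25} A. Balliu et al. Distributed algorithms for potential problems. arXiv:2507.12038, 2025.
\bibitem{BCK10} A. Bhalgat, T. Chakraborty, and S. Khanna. Approximating pure Nash equilibrium in cut, party affiliation, and satisfiability games. In \emph{EC}, 2010.
\bibitem{CFG17} I. Caragiannis, A. Fanelli, and N. Gravin. Short sequences of improvement moves lead to approximate equilibria in constraint satisfaction games. \emph{Algorithmica}, 77(4), 2017.
\bibitem{CFGS11} I. Caragiannis, A. Fanelli, N. Gravin, and A. Skopalik. Efficient computation of approximate pure Nash equilibria in congestion games. In \emph{FOCS}, 2011.
\bibitem{CJ23} I. Caragiannis and Z. Jiang. Computing better approximate pure Nash equilibria in cut games via semidefinite programming. In \emph{STOC}, 2023. arXiv:2211.04117.
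\bibitem{E74} I. Ekeland. On the variational principle. \emph{J. Math. Anal. Appl.}, 47(2), 1974.
\bibitem{EIO02} L. Engebretsen, P. Indyk, and R. O'Donnell. Derandomized dimensionality reduction with applications. In \emph{SODA}, 2002.
\bibitem{FGHS21} J. Fearnley, P. W. Goldberg, A. Hollender, and R. Savani. The complexity of gradient descent: CLS $=$ PPAD $\cap$ PLS. In \emph{STOC}, 2021.
\bibitem{FG95} U. Feige and M. X. Goemans. Approximating the value of two prover proof systems, with applications to MAX 2SAT and MAX DICUT. In \emph{ISTCS}, 1995.
\bibitem{FGLSS96} U. Feige, S. Goldwasser, L. Lov\'asz, S. Safra, and M. Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{J. ACM}, 43(2), 1996.
\bibitem{GW95} M. X. Goemans and D. P. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{J. ACM}, 42(6), 1995.
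\bibitem{GLS88} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{H01} J. H{\aa}stad. Some optimal inapproximability results. \emph{J. ACM}, 48(4), 2001.
\bibitem{JPY88} D. S. Johnson, C. H. Papadimitriou, and M. Yannakakis. How easy is local search? \emph{J. Comput. Syst. Sci.}, 37(1), 1988.
\bibitem{LRV13} A. Louis, P. Raghavendra, and S. Vempala. The complexity of approximating vertex expansion. In \emph{FOCS}, 2013.
\bibitem{MR99} S. Mahajan and H. Ramesh. Derandomizing approximation algorithms based on semidefinite programming. \emph{SIAM J. Comput.}, 28(5), 1999.
\bibitem{M01} T. Morioka. Classification of search problems and their definability in bounded arithmetic. Master's thesis, University of Toronto, 2001.
\bibitem{RST10} P. Raghavendra, D. Steurer, and P. Tetali. Approximations for the isoperimetric and spectral profile of graphs and related parameters. In \emph{STOC}, 2010.
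\bibitem{SY91} A. A. Sch\"affer and M. Yannakakis. Simple local search problems that are hard to solve. \emph{SIAM J. Comput.}, 20(1), 1991.
\bibitem{SV08} A. Skopalik and B. V\"ocking. Inapproximability of pure Nash equilibria. In \emph{STOC}, 2008.
\end{thebibliography}

\appendix
\section{Omitted proofs}

\paragraph{Proof of Claim~\ref{claim:move}.}
A switch by $j$ changes the status of her edges and of no others. Hence $u_j(S\oplus j)=U_j-u_j(S)$ and $\gain_S(j)=U_j-2u_j(S)$. Both conditions of the claim are thus equivalent to $u_j(S)\geq U_j/(p+1)$.\qed

\paragraph{Proof of Claim~\ref{claim:gain}.}
The edges whose status differs in $S$ and $S\oplus R$ are those with exactly one endpoint in $R$. This gives the formula. These edges weigh at most $\vol(R)$ in total, which bounds the change in $\Phi$ as well as the change in $u_j$. The last statement follows from $\gain_S(j)=U_j-2u_j(S)$.\qed

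\paragraph{Proof of Claim~\ref{claim:implementation}.}
\emph{The routine $\SDP$.} In terms of the Gram matrix of $(v_j)_{j\in L}$, the program maximizes a linear function whose coefficients have total absolute value $O(\vol(L))$. The feasible region is convex and bounded, and admits polynomial-time separation. It contains the Frobenius ball of radius $1/8$ around the matrix $X_0$ with diagonal entries $1/2$ and all other entries $1/4$. For any $\xi>0$, the ellipsoid method~\cite{GLS88}, run with a rational approximation of $\delta$, finds a rational matrix within distance $\xi$ of the region whose value is at least the optimum minus $\xi\vol(L)$. This takes time polynomial in the input size and $\log(1/\xi)$. Its convex combination with $X_0$, with weight $8\xi$ on $X_0$, is exactly feasible and loses a further $O(\xi\vol(L))$. We take $\xi$ to be a small constant multiple of $\min\{1,\eta/\vol(L)\}$.

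\emph{The routine $\ROUND$.} Let $\theta=\frac{\eta}{100(\vol(L)+\eta)}$, and let $M$ be a sufficiently large integer, polynomial in $n$ and $1/\theta$. The distribution of $z(g)$ depends only on $X$, so we may take the $v_j$ from a Cholesky factorization of $X$. By exact symmetric Gaussian elimination followed by approximate square roots, we compute vectors $\tilde v_j\in\frac1M\mathbb Z^n$ with $\|\tilde v_j-v_j\|\leq\theta$, and with $\tilde v_j=0$ for $j\notin L$.

Next, truncate a standard Gaussian to $[-M,M]$, round it to $\frac1M\mathbb Z$, and approximate the resulting probabilities symmetrically by rationals. This gives an explicit symmetric distribution that can be coupled with a standard Gaussian with mean squared error at most $\theta^2$. Let $\tilde g$ have independent coordinates with this distribution, coupled with $g$ coordinate by coordinate, and let $\tilde z_j=(\tilde g\cdot\tilde v_j)_+^2$. The coordinates of $\tilde g-g$ are independent and have mean zero. Writing $\|Y\|_2=(\E Y^2)^{1/2}$, we get
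\[
\|\tilde g\cdot\tilde v_j-g\cdot v_j\|_2\leq\|(\tilde g-g)\cdot\tilde v_j\|_2+\|g\cdot(\tilde v_j-v_j)\|_2\leq\theta(1+\theta)+\theta\leq3\theta.
\]
Since $|x_+^2-y_+^2|\leq|x-y|(|x|+|y|)$, the Cauchy--Schwarz inequality gives $\E|\tilde z_j-z_j(g)|\leq3\theta(2+3\theta)\leq9\theta$. Therefore
\[
\big|\E[F(\tilde z)]-\E[F(z(g))]\big|\leq9\theta\sum_{j\in L}\Big(U_j+\frac\eta{2n}\Big)\leq\frac\eta{10}.
\]

The routine fixes $\tilde g_1,\dots,\tilde g_n$ in turn, each to a value that maximizes the conditional expectation of $F(\tilde z)$, and outputs the resulting scores $z$. Thus $F(z)\geq\E[F(\tilde z)]$. Each term of $F(\tilde z)$ depends on just one pair $(\tilde g\cdot\tilde v_j,\tilde g\cdot\tilde v_k)$. All partial sums of these inner products are multiples of $1/M^2$ of absolute value at most $2nM$. The conditional distribution of a pair therefore has polynomial support, and at most $n$ convolutions compute it exactly. So all conditional expectations are computable in polynomial time.\qed

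\paragraph{Proof of Theorem~\ref{thm:hard}.}
We reduce from the PLS-complete problem \textsc{Iter}~\cite{M01} (see also~\cite{FGHS21}). Strings are ordered lexicographically. Given a circuit $C:\{0,1\}^d\to\{0,1\}^d$ with $C(0^d)>0^d$, the task is to find $x$ such that either $C(x)<x$, or $C(x)>x$ and $C(C(x))=C(x)$. Call $x$ \emph{valid} if $C(x)>x$. It suffices to find a valid $x$ for which $C(x)$ is not valid, because then $x$ or $C(x)$ is a solution.

We first encode validity in a graph $H$. Take a circuit of fan-in two that accepts exactly the valid strings. For each input position $j$, create a group of two nodes $[j,0]$ and $[j,1]$, one per value of that input. For each gate, create a group with one node per consistent assignment to its input and output wires; for the output gate, keep only the accepting assignments. Join two nodes if they disagree on a wire. Let $H$ have $N$ nodes and $K$ groups. The groups are cliques, so independent sets have at most $K$ nodes. Those with exactly $K$ nodes are the sets $I(x)$ that describe the computation on a valid string $x$. Put $A=32N$.

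\medskip\noindent\emph{A quadratic polynomial.} We build a multilinear quadratic polynomial $Q$ in $0/1$ variables. Every variable $y$ has a \emph{scale} $\omega_y$ and a colour, red or blue. Its \emph{marginal} at an assignment is $Q|_{y=1}-Q|_{y=0}$. An assignment is \emph{steady} if every variable $y$ with marginal at least $\omega_y/2$ is $1$, and every variable $y$ with marginal at most $-\omega_y/2$ is $0$. The variables are organized into gates and chains.

A \emph{gate} is a variable $y$ with a term of its own in $Q$. For a NOR gate, the term is $\omega_y\,y(1-2u-2u')$, where the inputs $u,u'$ have the colour of $y$ and may coincide. For a copy gate, it is $\omega_y\,y(2u-1)$, where the input $u$ has the other colour. With these gates we can express any Boolean circuit and deliver its outputs in either colour.

There is one \emph{chain} for each $i\in\{1,\dots,d\}$, with layers $\ell=1,\dots,h_i$. Suppressing the index $i$, layer $\ell$ has variables $e_\ell$, $f_\ell$, and $z_{\ell,v}$ for the nodes $v$ of $H$, all of scale $2^\ell$. We view $z_\ell$ as a set of nodes. The variables $e_\ell$ and $z_{\ell,v}$ are red for even $\ell$ and blue for odd $\ell$, and $f_\ell$ has the other colour. Let $b_i$ denote the value of $f_{h_i}$ in chain $i$. Layer $\ell$ of chain $i$ contributes to $Q$ the terms
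\[
2^\ell\Big(\sum_vz_{\ell,v}\,(2z_{\ell-1,v}+8e_{\ell-1}-9)+Ae_\ell\,(2f_\ell-1)+A^2f_\ell\,(2|z_\ell|-2K+1)-A^3\,\Pi(z_\ell)\Big),
\]
where the penalty is
\[
\Pi(z_\ell)=\sum_{\{u,v\}\in E(H)}z_{\ell,u}z_{\ell,v}+z_{\ell,[i,0]}+\sum_{j<i}\big(z_{\ell,[j,0]}\,\beta_j+z_{\ell,[j,1]}\,\bar\beta_j\big).
\]
Here $\beta_j$ and $\bar\beta_j$ are gates of the colour of $z_\ell$ that compute $b_j$ and $1-b_j$. A constant number of gates attached to $f_{h_j}$ provide them in both colours.

The variables $e_0$ and $z_{0,v}$ are shared by all chains. They are red output gates of a \emph{control circuit} that reads the top layers. If all $b_i$ are zero, this circuit sets $x=0^d$. Otherwise it takes the largest $i$ with $b_i=1$ and reads $x_j=z_{h_i,[j,1]}$, $j=1,\dots,d$, from chain $i$. If $C(x)$ is valid, it outputs $e_0=1$ and $z_0=I(C(x))$. If not, it outputs zeros.

To fix the scales, form a list: chain $1$, the gates attached to $f_{h_1}$, chain $2$, and so on, with the gates of the control circuit last and every gate after its inputs. Let $T$ be the least power of two with $T\geq16A^3$. The $r$-th item from the end gets scale $T^r$, where the scale of chain $i$ means $2^{h_i}$. This defines the $h_i$, and $Q$ has polynomial size.

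\medskip\noindent\emph{Steady assignments yield solutions.} Fix a steady assignment. Apart from its own term, a gate $y$ occurs in later items of the list, with total absolute coefficient at most $2A^3\omega_y(T^{-1}+T^{-2}+\cdots)\leq\omega_y/4$. It may also occur as $e_0$ or $z_{0,v}$, with total absolute coefficient at most $dA\leq\omega_y/4$. Its own term contributes at least $\omega_y$ in absolute value to its marginal. So every gate has the correct value.

Similarly, the gates that read a top layer change its marginals by at most half its scale. Leave this contribution out and measure in units of $2^\ell$. Then a marginal of at least $1$ forces the value $1$, and a marginal of at most $-1$ forces the value $0$. With $z_{h_i+1}=\emptyset$, the marginals in layer $\ell$ are
\begin{align*}
z_{\ell,v}:&\quad2z_{\ell-1,v}+8e_{\ell-1}-9+4z_{\ell+1,v}+2A^2f_\ell-A^3p_{\ell,v},\\
f_\ell:&\quad A^2(2|z_\ell|-2K+1)+2Ae_\ell,\\
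e_\ell:&\quad A(2f_\ell-1)+16|z_{\ell+1}|,
\end{align*}
where the non-negative integer $p_{\ell,v}$ is the marginal of $z_{\ell,v}$ in $\Pi$. By the first line, $p_{\ell,v}\geq1$ forces $z_{\ell,v}=0$, so $\Pi(z_\ell)=0$. By the second, $f_\ell=1$ if and only if $|z_\ell|=K$. By the third, $e_\ell=f_\ell$. Hence, if $b_i=1$, the top layer of chain $i$ holds the set $I(\cdot)$ of a valid string that starts with $b_1\dots b_i$. It follows that the string $x$ of the control circuit is valid and satisfies $x\geq b$, where $b=b_1\dots b_d$.

Suppose that $C(x)$ is valid. Since $C(x)>x\geq b$, there is an $i$ such that $b_i=0$ and $C(x)$ starts with $b_1\dots b_{i-1}1$. In chain $i$ we then have $e_0=1$, $\Pi(z_0)=0$, and $e_{h_i}=0$. Let $\ell<h_i$ be the largest index with $e_\ell=1$. Then $|z_\ell|=K$ and $\Pi(z_\ell)=0$, and the variables $e$ and $f$ vanish in all higher layers. If layer $\ell+2$ exists, the marginals of its $z$-variables are at most $2-9+4$, so in any case $z_{\ell+2}=\emptyset$. The marginal of $z_{\ell+1,v}$ is therefore $2z_{\ell,v}-1-A^3p_{\ell+1,v}$. This gives $z_{\ell+1}\subseteq z_\ell$. Hence $p_{\ell+1,v}=0$ for every $v\in z_\ell$, and so $z_{\ell+1}=z_\ell$. But then $e_{\ell+1}=1$, a contradiction. Thus $x$ is valid and $C(x)$ is not.

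\medskip\noindent\emph{From $Q$ to a cut game.} By inspection, the monomials containing a variable $y$ have total absolute coefficient at most $A^4\omega_y$. A quadratic monomial has a negative coefficient if its variables have the same colour, and a positive one otherwise. Replace every blue variable by one minus a new variable. Now all quadratic coefficients are negative, and the bound becomes $2A^4\omega_y$.

Create a player for each variable and two more players $o$ and $o'$. Let $\chi(\cdot,\cdot)$ indicate that two players are on different sides, and read the value of $y$ as $\chi(o,y)$. If $\chi(o,o')=1$, then
\[
-y=\chi(o',y)-1\qquad\text{and}\qquad-uy=\tfrac12\big(\chi(u,y)+\chi(o',u)+\chi(o',y)\big)-1.
\]
These identities turn the monomials into edges of non-negative weight, with $U_y\leq2A^4\omega_y$, such that $\Phi-Q$ is constant on the states with $\chi(o,o')=1$. Join $o$ and $o'$ by an edge that weighs more than twice all other edges together. This edge is cut in every $2$-approximate equilibrium. Finally, add polynomially many isolated players so that $n^{-c}<1/(4A^4)$. In a $(1+n^{-c})$-approximate equilibrium, a switch by $y$ gains at most $n^{-c}U_y<\omega_y/2$. The corresponding assignment is thus steady, and it yields a solution of \textsc{Iter}.\qed

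\end{document}
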